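\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\CIc}{C^\infty_{\rm c}}
\newcommand{\tP}{\widetilde P}
\newcommand{\hPi}{\widehat\Pi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\comp}{{\rm comp}}
\newcommand{\WF}{\operatorname{WF}_h}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
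\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title[Resonance bands and Weyl laws]{Resonance bands and Weyl laws\\ for normally hyperbolic trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the resonances generated by a normally hyperbolic trapped set lie in horizontal bands, and that each isolated group of bands obeys a Weyl law. The trapped set is a $C^1$ symplectic manifold of any codimension, with stable and unstable distributions which are merely continuous. In every gap, at depth $\nu h$, the resolvent is $\cO(h^{-1-\nu/\lambda_{\min}-\epsilon})$, where $\lambda_{\min}$ is the minimal transversal expansion rate. This power cannot be lowered in general. The resonance free strip of Nonnenmacher and Zworski is the first of these gaps.
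\end{abstract}

\maketitle

\section{Statement of results}

\subsection{Introduction}

Nonnenmacher and Zworski \cite[Theorem 2]{NZ} proved that a smooth normally hyperbolic trapped set produces a resonance free strip below the real axis, in which the resolvent is bounded by an unspecified power of $h^{-1}$. Under weaker assumptions, we describe what lies below that strip. We find further gaps, count the resonances between them, and give the power of $h$ in each gap.

We begin with the simplest setting,
\begin{equation}\label{eq:schr}
P=-h^2\Delta+V(x),\qquad V\in\CIc(\RR^n;\RR),\qquad p=|\xi|^2+V(x).
\end{equation}
Fix $0<\delta<E_0$, and let $K$ be the union of the bounded trajectories of $H_p$ in $\{|p-E_0|<\delta\}$. Suppose that $K$ is a $C^1$ symplectic manifold of codimension $2d$ and that the flow is hyperbolic transversally to it, as in \eqref{eq:NH0} and \eqref{eq:NH} below. The extreme transversal expansion rates $\lambda_{\min}\le\lambda_{\max}$ define the bands
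\begin{equation}\label{eq:bands}
\big[(k+\tfrac d2)\lambda_{\min},\ (k+\tfrac d2)\lambda_{\max}\big],\qquad k=0,1,2,\dots
\end{equation}

\begin{thm}\label{t:1}
Let $P$ and $K$ be as above, and let $I\subset(E_0-\delta,E_0+\delta)$ be a compact interval. Suppose that $\nu>0$ lies in none of the bands \eqref{eq:bands}, and that exactly $k$ of them lie in $(0,\nu)$. Then for small $h$ there are no resonances on $I-i\nu h$, and for $\chi\in\CIc(\RR^n)$ and $\epsilon>0$ the continued resolvent satisfies
\begin{equation}\label{eq:t1}
\|\chi(P-z)^{-1}\chi\|\le Ch^{-1-\nu/\lambda_{\min}-\epsilon},\qquad z\in I-i\nu h .
\end{equation}
If $K\cap p^{-1}(\partial I)$ has measure zero in $K$, then the number of resonances in $I-ih[0,\nu]$, counted with multiplicity, is
\[
(2\pi h)^{d-n}\Big(\binom{k+d-1}{d}\vol\big(K\cap p^{-1}(I)\big)+o(1)\Big),
\]
where $\vol$ is the symplectic volume of $K$.
\end{thm}

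The main result, Theorem \ref{t:2}, is stated in the setting of \cite{NZ}. It replaces \eqref{eq:bands} by a smaller set, defined by the linearized flow.

The first gap goes back to G\'erard--Sj\"ostrand \cite{GS2} for analytic operators. They allowed trapped sets of low regularity, but had no polynomial resolvent bound. For smooth operators the gap is due to Wunsch--Zworski \cite{WZ} when $d=1$ and the incoming and outgoing tails are smooth, and to \cite{NZ} in general.

Apart from fixed points, closed orbits \cite{GS1} and integrable models, we know of two settings in which the region below the first gap has been described. The first is that of Dyatlov, who assumes that $d=1$ and that the flow is $r$-normally hyperbolic for large $r$, so that the tails are $C^r$. He proved a Weyl law for the first band when $\lambda_{\max}<2\lambda_{\min}$ \cite{Dy1}, and the existence of the deeper gaps \cite{Dy2}. In \cite[\S2.2]{Dy1} he proposed three extensions: Weyl laws in the deeper bands, the pinching condition $\lambda_{\max}<3\lambda_{\min}$ for the first band, and higher codimension. Theorem \ref{t:1} gives all three, with no condition on the expansion rates along $K$. The second setting is that of Faure--Tsujii \cite{FT1,FT2}, who obtained bands and Weyl laws for the transfer operators of prequantum Anosov maps and of contact Anosov flows. There the trapped set is smooth and explicit. Theorem \ref{t:2} shows that their description holds for general Hamiltonians with normally hyperbolic trapping, even when $K$ is only $C^1$.

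The bound \eqref{eq:t1} also improves the known ones for $d=1$ and smooth tails. In the first gap \cite{Dy2} gives $o(h^{-2})$, and a version which interpolates between the exponents $1$ and $2$ is given by Hintz \cite[Theorem 9.28]{Hi}. In the gap below $k$ bands \cite{Dy2} gives $\cO(h^{-k-2})$, with refinements indicated in a remark. The exponent in \eqref{eq:t1} stays below $\frac32$ and $k+\frac32$ respectively. In the other direction, Dyatlov--Waters \cite[Theorem 1]{DW} proved the lower bound $h^{-1-\nu/\Lambda+\epsilon}$ at regular energies in odd dimensions. Here $\Lambda$ is the maximal Lyapunov exponent along any trajectory trapped in the past but not in the future. Hence, on letting $\delta\to0$, the power in \eqref{eq:t1} is optimal in every gap for a closed hyperbolic orbit whose expanding multipliers have equal moduli.

We do not claim that this power is optimal for every flow, and we do not count resonances at depths where the bands overlap.

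\smallskip\noindent\textbf{Notation.}
Norms without subscripts are $L^2$ norms or $L^2\to L^2$ norms, and $\|\cdot\|_{\tr}$ is the trace norm. Upper limits and $o(1)$ refer to $h\to0$ with all other parameters fixed. We fix $\theta\in\CIc((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. For the classes $\Psi^k$ and $\Psi^\comp$, the principal symbol $\sigma$ and the wave front set $\WF$, see \cite[Appendix E]{DZ}.

\subsection{Motivation}

The operator $P=\lambda(yhD_y+h/2i)$ on $\RR$ has the propagator
\[
e^{-itP/h}f(y)=e^{-\lambda t/2}f(e^{-\lambda t}y).
\]
Taylor's formula at $y=0$ is its resonance expansion. The monomial $y^k$ decays at the rate $\nu=(k+\frac12)\lambda$. The projector $f\mapsto y^kf^{(k)}(0)/k!$, cut off to a bounded region in $(y,hD_y)$, has norm of order $h^{-k-1/2}=h^{-\nu/\lambda}$. This accounts for the power in \eqref{eq:t1}.

When $K$ has positive dimension, the rate $\lambda$ depends on the trapped trajectory, so each level spreads into a band. Each cell of volume $(2\pi h)^{n-d}$ in $K$ should carry one copy of the transversal model, and this suggests the Weyl law.

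\subsection{Assumptions and the result}\label{s:ass}

Let $X$ be a compact manifold of dimension $n$ with a smooth density. Let $P\in\Psi^{m_P}(X)$ and $W\in\Psi^{m_W}(X)$ be self-adjoint, with $m_P>0$, $0\le m_W\le m_P$ and $W\ge0$. Their principal symbols $p,w$ are independent of $h$. As in \cite{NZ}, we assume that the flow $\varphi_t=\exp tH_p$ is complete and that
\[
|p-iw|\ge\la\xi\ra^{m_P}/C-C,\qquad 1+w\ge\la\xi\ra^{m_W}/C .
\]
Put $\tP=P-iW$. Then $\tP-z:H^{m_P}\to L^2$ is Fredholm of index zero, and $\cR(z)=(\tP-z)^{-1}$ is meromorphic, with norm at most $1/\Im z$ for $\Im z>0$. For $I\subset\RR$ define
\[
\Gamma^\pm_I=\{\rho\in p^{-1}(I):\ w(\varphi_{\mp t}(\rho))=0\text{ for all }t\ge0\},\qquad K_I=\Gamma_I^+\cap\Gamma_I^- .
\]
These sets are compact when $I$ is. We fix $\delta>0$, write $K=K_{(-\delta,\delta)}$, and assume that $\overline K\cap\WF(W)=\varnothing$ and that
\begin{equation}\label{eq:NH0}
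\text{$K$ is a $C^1$ symplectic submanifold of $T^*X$ of codimension $2d\ge2$.}
\end{equation}
Fix a complete Riemannian metric on $T^*X$. We assume that the symplectic complement $\cN$ of $TK$ has a continuous invariant splitting such that, for some $\lambda>0$,
\begin{equation}\label{eq:NH}
\cN=E^+\oplus E^-,\qquad \|d\varphi_{\mp t}|_{E^\pm}\|\le Ce^{-\lambda t},\quad t\ge0 .
\end{equation}
Write $J_t=d\varphi_t|_{E^+}$. Let $\lambda_{\min}$ be the supremum of the admissible $\lambda$ in \eqref{eq:NH}, and let $\lambda_{\max}$ be the infimum of the $\lambda$ for which $\|J_t\|\le Ce^{\lambda t}$, $t\geq 0$.

\begin{rem}
The assumptions of \cite[Theorem 2]{NZ} imply ours: by \cite[Lemma 4.1]{NZ}, placing $E^\pm$ inside $\cN$ is no restriction. We have dropped the smoothness of $K$, the condition $dp\ne0$ on $K$, and the auxiliary bounds on the derivatives of $w$. The class $C^1$ is the natural one here. When the transversal rates dominate the tangential ones, it is the regularity which the invariant manifold is guaranteed to retain under perturbation \cite{HPS}.
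\end{rem}

The linearized flow acts on functions on the fibres of $E^+$ by
\begin{equation}\label{eq:M}
M_tf=|\det J_t|^{-1/2}f\circ J_t^{-1},\qquad M_t:L^2(E^+_\rho)\to L^2(E^+_{\varphi_t(\rho)}).
\end{equation}
It preserves the bundle $\cP_k\to K$ of homogeneous complex polynomials of degree $k$. We call $\nu\in\RR$ a \emph{gap value} if each $\cP_k$ has a continuous invariant splitting $\cP_k=\cF_k\oplus\cG_k$ such that, for some $C,\beta>0$,
\begin{equation}\label{eq:gap}
\|M_{-t}|_{\cF_k}\|\le Ce^{(\nu-\beta)t},\qquad \|M_t|_{\cG_k}\|\le Ce^{-(\nu+\beta)t},\qquad t\ge0 .
\end{equation}
This is an exponential dichotomy in the sense of Sacker--Sell \cite{SS}. When $(k+\frac d2)\lambda_{\min}>\nu$ it holds with $\cF_k=0$. Thus
\[
\cF^\nu=\bigoplus_k\cF_k
\]
has finite, locally constant rank. It consists of the polynomials which decay more slowly than $e^{-\nu t}$. Every $\nu$ outside the bands \eqref{eq:bands} is a gap value. In the notation of Theorem \ref{t:1}, $\cF^\nu$ then consists of all polynomials of degree less than $k$, and has rank $\binom{k+d-1}d$.

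\begin{thm}\label{t:2}
Suppose that $P$ and $W$ satisfy the assumptions above, and let $I\subset(-\delta,\delta)$ be a compact interval.

\noindent{\rm(i)} For every compact set $\Theta$ of gap values and every $\epsilon>0$ there are $C,h_0>0$ such that, for $0<h<h_0$,
\[
\|(P-iW-z)^{-1}\|\le Ch^{-1-\max(\nu,0)/\lambda_{\min}-\epsilon},\qquad z\in I-i\nu h,\quad\nu\in\Theta .
\]

\noindent{\rm(ii)} If $\nu>0$ is a gap value and $\vol(K_{\partial I})=0$, then, with algebraic multiplicities,
\[
\#\{z\in\Spec\tP:\ \Re z\in I,\ \Im z>-\nu h\}=(2\pi h)^{d-n}\Big(\int_{K_I}\rank\cF^\nu\,d\vol+o(1)\Big).
\]
\end{thm}

Subtracting (ii) for two gap values counts the eigenvalues between them. The condition on $\partial I$ is automatic when $dp\neq0$ on $K$, since $H_p$ is then a nonzero vector tangent to the symplectic manifold $K$, and so $dp|_{TK}\ne0$.

Let $\lambda_0=\liminf_{t\to\infty}t^{-1}\inf_K\log|\det J_t|$. Every $\nu<\lambda_0/2$ is a gap value, with $\cF^\nu=0$. We therefore recover \cite[Theorem 2]{NZ}, now for $C^1$ trapped sets and with an explicit constant $c_0$.

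\begin{cor}\label{c:3}
For every $c_0>1/\lambda_{\min}$ and $0<\epsilon<\lambda_0/2$, and for small $h$,
\[
\|(P-iW-z)^{-1}\|\le Ch^{-1+c_0\Im z/h}\log(1/h),\qquad z\in I-ih[0,\lambda_0/2-\epsilon].
\]
\end{cor}

\section{Outline of the proof of Theorem \ref{t:2}}

We estimate solutions of $(hD_t+\tP)u=f$ on the whole time axis, in the norm $\sup_te^{\nu t}\|Au(t)\|_m$. Here $A$ is a cut-off to a neighbourhood of $K_I$, and $m$ is a phase space weight with values between $h^{s/2}$ and $h^{-s/2}$, up to constants. All propagation times are independent of $h$. For this reason we only need $K$ to be asymptotically flat at the scale $h^{1/2}$, which is what $C^1$ regularity provides.

\smallskip\noindent\textbf{Step 1.}
Outside an $\cO(h^{1/2})$ neighbourhood of $K$ the weight decreases along the flow at a rate close to $s\lambda_{\min}$. If this rate exceeds $\nu$, then $u$ is controlled by its part in that neighbourhood (\S\S\ref{s:dyn}, \ref{s:weights}). Passing from $\|\cdot\|_m$ to $L^2$ costs $h^{-s}$, which gives the power in Theorem \ref{t:2}. Weights built from invariant cones, and varying slowly at the scale $h^{1/2}$, are used in \cite{NZ}. Ours are only Lipschitz and keep track of the exact rate.

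\smallskip\noindent\textbf{Step 2.}
In that neighbourhood we quantize continuous families $a$ of operators on $L^2(E^+_\rho)$, in the spirit of Boutet de Monvel \cite{BdM}. The propagator acts on such symbols through $M_t$. At a gap value we split $a=a_1+a_2$, so that $a_1$ becomes small on propagating in one direction of time and $a_2$ in the other (\S\ref{s:near}). This closes the estimate (\S\ref{s:res}). The use of wave packets, and of Taylor expansion in the linearized transversal dynamics, follows Faure--Tsujii \cite{FT1,FT2}.

\smallskip\noindent\textbf{Step 3.}
As in \cite{Sj} and \cite{Dy1}, a determinant expresses the smoothed counting function as the trace of a contour integral of $\cR(z)$. We apply the estimate from Steps 1 and 2 to this integral. It shows that the trace comes from the $\cO(h^{1/2})$ neighbourhood of $K$, and that the symbol there is the projector onto $\cF^\nu$ (\S\ref{s:weyl}).

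\section{Preliminaries}\label{s:pre}

Throughout, $I$ is a compact interval and $I_0$ an open interval with $I\subset I_0\Subset(-\delta,\delta)$. We put
\[
r=\min(1,\dist(\cdot,K)),\qquad \ell=1+h^{-1/2}r,\qquad \delta_h(\rho,\rho')=1+h^{-1/2}\dist(\rho,\rho').
\]
Choose a self-adjoint $P_0\in\Psi^\comp$, with $h$-independent principal symbol, which equals $\tP$ microlocally near $\overline K$. Put $U(t)=e^{-itP_0/h}$. The Hamiltonian flow $\varphi^0_t$ of $\sigma(P_0)$ agrees with $\varphi_t$ on trajectory segments which stay near $\overline K$.

\subsection{Semiclassical quantization}\label{s:quant}

Take finitely many charts $X_\gamma\simeq\RR^n$, and identify $L^2(X_\gamma)$ with $L^2(\RR^n)$ by means of half-densities. Choose real $\phi_\gamma,\phi'_\gamma\in\CIc(X_\gamma)$ with $\sum\phi_\gamma^2=1$ and $\phi_\gamma'=1$ near $\supp\phi_\gamma$, and set
\[
\Op(a)=\sum_\gamma\phi_\gamma\,(\phi'_\gamma a)^w(x,hD)\,\phi_\gamma .
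\]
We write $a\in S_{1/2}$ if $a$ is supported in a fixed compact set and $\partial^\alpha a=\cO(h^{-|\alpha|/2})$. By rescaling \cite[Theorem 4.23]{Zw} and \cite[Theorem 9.4]{DS}, there is $N=N(n)$ such that
\begin{equation}\label{eq:CV}
\|\Op(a)\|\le C\sum_{|\alpha|\le N}h^{|\alpha|/2}\|\partial^\alpha a\|_{L^\infty},\qquad
\|\Op(a)\|_{\tr}\le Ch^{-n}\sum_{|\alpha|\le N}h^{|\alpha|/2}\|\partial^\alpha a\|_{L^1}.
\end{equation}
The following identities hold modulo $\cO(h^{1/2})$ in operator norm, for $a\in S_{1/2}$, $Y\in\Psi^0$ and fixed $t$; see \cite[\S\S3.2, 3.3]{NZ} and \cite[\S5]{DD}, with the second parameter fixed.
\begin{equation}\label{eq:half}
\begin{gathered}
\Op(a)\equiv a^w(x,hD)\quad\text{if $a$ is supported over a compact subset of one chart},\\
Y\Op(a)\equiv\Op(a)Y\equiv\Op(\sigma(Y)a),\qquad U(-t)\Op(a)U(t)\equiv\Op(a\circ\varphi^0_t).
\end{gathered}
\end{equation}

\subsection{Weighted norms}\label{s:norms}

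Give $Z=\bigsqcup_\gamma T^*X_\gamma$ the measure $(2\pi h)^{-n}d\rho$, and regard functions on $T^*X$ as functions on $Z$. For $\rho=(x,\xi)\in T^*X_\gamma$ put
\[
e_\rho(x')=(\pi h)^{-n/4}\phi_\gamma(x')\,e^{i\la\xi,x'-x\ra/h-|x'-x|^2/2h},\qquad \cT u(\rho)=\la u,e_\rho\ra .
\]
Then $\cT:L^2(X)\to L^2(Z)$ is an isometry. A \emph{weight} is an $h$-dependent continuous function $m$ on $T^*X$ such that, for some constants $C,N_0,\kappa$,
\begin{equation}\label{eq:weight}
h^{N_0}/C\le m\le Ch^{-N_0},\qquad |m(\rho)/m(\rho')-1|\le\kappa\,\delta_h(\rho,\rho')^{N_0}.
\end{equation}
The function $\ell$ is a weight, and products and powers of weights are weights. We define the Hilbert norm $\|u\|_m=\|m\cT u\|$ and write $\|\cdot\|_{m\to m'}$ for the operator norms. The weight $1$ gives the $L^2$ norm. An error which is $\cO(h^\infty)$ on $L^2$, in operator or trace norm, remains so in all these norms.

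\begin{lem}\label{l:schur}
Let $m,m'$ be weights.

\noindent{\rm(a)} For $a\in S_{1/2}$,
\[
\|\Op(a)\|_{m\to m'}\le C\max_{|\alpha|\le N}\sup\big(h^{|\alpha|/2}|\partial^\alpha a|\,m'/m\big)+\cO(h^\infty),
\]
where $C,N$ depend only on the weights and on the compact set containing $\supp a$.

\noindent{\rm(b)} If $Y\in\Psi^\comp$, $\mathcal U$ is a neighbourhood of $\WF(Y)$ and $|t|\le T$, then
\[
\|U(t)Yu\|_m\le(\|Y\|+C\kappa)\,\|\mathbf 1_{\mathcal U}\,(m\circ\varphi^0_t)\,\cT u\|+\cO(h^\infty)\|u\|,
\]
where $\kappa$ is the constant in \eqref{eq:weight} and $C$ depends only on $Y,\mathcal U,T,N_0$.
\end{lem}

\begin{proof}
For an operator $F$, the kernel of $\cT F\cT^*$ is $\la Fe_\rho,e_{\rho'}\ra$. For $Y\in\Psi^\comp$ we have $\mathbf 1_{Z\setminus Z_0}\cT Y=\cO(h^\infty)$, where $Z_0\subset Z$ is a compact set lying over any prescribed neighbourhood of $\WF(Y)$. So we may restrict $\rho,\rho'$ to compact sets, with $\rho$ over $\mathcal U$ in case (b). On such sets $\delta_h^{-2n-1}$ has bounded integral in each variable.

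(a) Work in the chart $X_\gamma$ and dilate phase space by $h^{-1/2}$. The function $\phi_\gamma e_\rho$ is either $\cO(h^\infty)$, or is the phase space translate to $\rho$ of a function from a bounded subset of $\mathscr S$. The Wigner function of two such translates is a Schwartz function centred at their midpoint, multiplied by a plane wave whose frequency has size $h^{-1/2}|\rho-\rho'|$. We pair it with the symbol and integrate by parts. This bounds the kernel by $\delta_h(\rho,\rho')^{-N_1}m(\rho)/m'(\rho')$, for any $N_1$, times a seminorm of the stated form. Schur's test gives (a).

(b) If the principal symbol of $Y_1\in\Psi^0$ vanishes at $\rho$, then $Y_1^NYe_\rho$ and $Y_1^Ne_\rho$ are $\cO(h^{N/2})$. For real $f\in\CIc(T^*X)$, Egorov's theorem therefore gives
\[
\|(\Op(f)-f(\rho'))^Ne_{\rho'}\|+\|(\Op(f)-f(\varphi_t^0\rho))^NU(t)Ye_\rho\|\le C_Nh^{N/2}.
\]
The difference of the two self-adjoint operators appearing here is the number $f(\rho')-f(\varphi^0_t\rho)$. We expand its powers by the binomial formula, and let $f$ run through the components of an embedding of a large compact set. This gives
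\[
|\la U(t)Ye_\rho,e_{\rho'}\ra|\le C_N\,\delta_h(\rho',\varphi^0_t\rho)^{-N}.
\]
Let $\mathbf F$ be $\cT U(t)Y\cT^*$ restricted to the compact sets above, so that $\|\mathbf F\|\le\|Y\|$. By \eqref{eq:weight} and Schur's test, $\|m\mathbf F(m\circ\varphi^0_t)^{-1}-\mathbf F\|\le C\kappa$. This proves (b).
\end{proof}

We call an operator $F$ \emph{concentrated} if $F$ and $F^*$ are $\cO(1)_{1\to\ell^N}$ for all $N$, and if $YF$ and $FY$ are $\cO(h^\infty)$ whenever $Y\in\Psi^0$ and $\WF(Y)\cap\overline K=\varnothing$. Concentrated operators form an algebra. By Lemma \ref{l:schur}(b) and the invariance of $K$, it is stable under multiplication on either side by $U(t)$ and by $\Psi^\comp$.

Suppose that $\ell^{-s}/C\le m\le C\ell^s$. Then a concentrated $F$ is $\cO(1)_{1\to m}$, and by duality it is $\cO(1)_{m\to1}$. Since $\|F^*v\|^2_{\ell^s}\le\|F^*v\|\,\|F^*v\|_{\ell^{2s}}$, we also have
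\begin{equation}\label{eq:upgrade}
F\text{ concentrated and }\|F\|=o(1)\quad\Longrightarrow\quad\|F\|_{m\to1}=o(1).
\end{equation}

\subsection{Propagation estimates}

Fix any $C_0$. The following statements hold uniformly for $z\in I+ih[-C_0,C_0]$ and small $h$.
\begin{itemize}
\item[(P1)] If $Y\in\Psi^\comp$ is elliptic on $K_I$, then $\|u\|\le C\|Yu\|+Ch^{-1}\|(\tP-z)u\|$.
\item[(P2)] If $Y\in\Psi^0$ and $\WF(Y)\cap\Gamma_I^+=\varnothing$, there is $Y'\in\Psi^0$ with $\WF(Y')\cap K_I=\varnothing$ and
\[
\|Yu\|\le Ch^{-1}\|Y'(\tP-z)u\|+\cO(h^\infty)\|u\|.
\]
The same holds with $\Gamma_I^-$ and $(\tP-z)^*$.
\item[(P3)] If $Q\in\Psi^\comp$, $\sigma(Q)\ge0$, and $\sigma(Q)>0$ on $K_I$, then $\cR_Q(z)=(\tP-iQ-z)^{-1}$ exists and is $\cO(h^{-1})$.
\end{itemize}
These are standard consequences of the elliptic estimate and of propagation of singularities with absorption \cite[Theorems E.33 and E.47]{DZ}; compare \cite[\S2.3]{Dy2}. The dynamical input is that a backward trajectory starting in $p^{-1}(I)\setminus\Gamma^+_I$ reaches $\{w>0\}$ without meeting $K_I$, while one starting in $\Gamma_I^+$ accumulates only on $K_I$.

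\section{Classical dynamics}\label{s:dyn}

The flow is symplectic, so by \eqref{eq:NH} the spaces $E^\pm_\rho$ are Lagrangian in $\cN_\rho$. We use the symplectic form to identify $\cN_\rho$ with $T^*E^+_\rho$, and write its points as $(y,\eta)$, with $y\in E^+_\rho$ and $\eta\in E^-_\rho$. Then $d\varphi_t(y,\eta)=(J_ty,{}^TJ_t^{-1}\eta)$. Let $\pi_\rho$ be the projection onto $\cN_\rho$ along $T_\rho K$. Since $K$ is $C^1$, in local coordinates we have
\begin{equation}\label{eq:C1}
r(\rho+\zeta)=\dist(\zeta,T_\rho K)+o(|\zeta|),\qquad \dist(\zeta,T_\rho K)\asymp|\pi_\rho\zeta|,
\end{equation}
as $\zeta\to0$, locally uniformly in $\rho\in K$. From now on we fix $0<\lambda<\lambda_{\min}$.

\begin{lem}\label{l:g}
There are Lipschitz functions $0\le g_\pm\le Cr$ on $T^*X$ and a set $\cV=\{r<\epsilon_0\}\cap p^{-1}(I_0)$, $\epsilon_0>0$, with the following properties.
\begin{itemize}
\item[(i)] $g_++g_-\ge r/C$ on $\cV$.
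\item[(ii)] If $t\geq0$ and $\varphi_{[0,t]}(\rho)\subset\cV$, then $g_+(\varphi_t\rho)\le e^{-\lambda t}g_+(\rho)$ and $g_-(\varphi_t\rho)\ge e^{\lambda t}g_-(\rho)$.
\item[(iii)] If $\rho\in\Gamma_I^\pm$ and $r(\rho)$ is small enough, then $r(\varphi_{\mp t}\rho)\le Ce^{-\lambda t}r(\rho)$ for $t\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
Take $\lambda<\lambda'<\lambda_{\min}$. Write a point near $K_{\overline I_0}$ as $\rho+\zeta$, where $\rho$ is a nearest point of $K$. One of the two components of $\pi_\rho\zeta$ has length at least $c|\zeta|$. By \eqref{eq:NH}, one of the maps $d\varphi_{\pm t_0}$ expands it by a factor of at least $ce^{\lambda't_0}$, with $c$ independent of $t_0$. Fix $t_0$ large and put $\Lambda=e^{\lambda t_0}$. Then \eqref{eq:C1} gives
\begin{equation}\label{eq:three}
\max(r\circ\varphi_{t_0},\,r\circ\varphi_{-t_0})\ge(\Lambda+1)r\quad\text{near }K_{\overline I_0}.
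\end{equation}
The functions $f_\pm=\max(r\circ\varphi_{\mp t_0}-r,0)$ are Lipschitz, have compact support and vanish on $K$. By \eqref{eq:three}, $f_++f_-\ge\Lambda r$ near $K_{\overline I_0}$.

If $f_+\circ\varphi_{t_0}>0$ at such a point, then $r\circ\varphi_{t_0}<r$ there. Hence \eqref{eq:three} forces $f_+\ge\Lambda r\ge\Lambda f_+\circ\varphi_{t_0}$. The same argument applies with time reversed. Thus
\[
\Lambda f_+\circ\varphi_{t_0}\le f_+,\qquad \Lambda^{-1}f_-\circ\varphi_{t_0}\ge f_-\qquad\text{near }K_{\overline I_0}.
\]
Put $g_\pm=\int_0^{t_0}e^{\pm\lambda t}f_\pm\circ\varphi_t\,dt$ and take $\epsilon_0$ small. Then (i) is clear, and (ii) follows from
\[
\partial_t\big(e^{\pm\lambda t}g_\pm\circ\varphi_t\big)=e^{\pm\lambda t}\big(\Lambda^{\pm1}f_\pm\circ\varphi_{t_0}-f_\pm\big)\circ\varphi_t .
\]

We prove (iii) for $\Gamma^+_I$; the other case is symmetric. First, the backward trajectory stays in $\cV$. Otherwise there are $\rho_j\in\Gamma^+_I$ and $t_j\ge0$ with $r(\rho_j)\to0$ and $r(\varphi_{-t_j}\rho_j)\ge\epsilon_0$. Then $t_j\to\infty$, so a limit point of $\varphi_{-t_j}\rho_j$ lies in $K_I$, which is impossible. Now (ii) and the boundedness of $g_+$ show that $g_+=0$ along the backward trajectory. Hence $r(\varphi_{-t}\rho)\le Cg_-(\varphi_{-t}\rho)\le Ce^{-\lambda t}r(\rho)$.
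\end{proof}

We take $\epsilon_0$ so small that $\tP=P_0$ microlocally on $\{r<2\epsilon_0\}$.

The following compactness argument will be used several times. Let $h_j\to0$, and let the points $\rho_j'$ lie in a compact subset of $p^{-1}((-\delta,\delta))$. After passing to a subsequence, either $\ell(\rho_j')\to\infty$, or in local coordinates
\begin{equation}\label{eq:seq}
\rho_j'=\rho_j+h_j^{1/2}\zeta_j,\qquad K\ni\rho_j\to\rho\in K,\qquad\zeta_j\to\zeta .
\end{equation}
We call this the \emph{sequence alternative}.

\begin{lem}\label{l:limit}
Suppose that \eqref{eq:seq} holds with $\rho\in K_{I_0}$ and $\pi_\rho\zeta=(y,\eta)$. Then
\[
\limsup h_j^{-1/2}g_-(\rho_j')\le C|y|,\qquad\liminf h_j^{-1/2}g_+(\rho'_j)\ge|\eta|/C-C|y|,
\]
with $C$ independent of $\rho$ and $\zeta$.
\end{lem}

\begin{proof}
For fixed $t\ge0$ and large $j$, Lemma \ref{l:g} gives $g_-(\rho_j')\le Ce^{-\lambda t}r(\varphi_t\rho_j')$. If $y=0$, then by \eqref{eq:C1} the first upper limit is at most $Ce^{-\lambda t}|\eta|$ for every $t$, so it vanishes. The general case follows because $g_-$ is Lipschitz. The second inequality follows from the first and Lemma \ref{l:g}(i).
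\end{proof}

\section{Analysis near the trapped set}\label{s:near}

\subsection{Operator valued symbols on $K$}

Let $\cA$ be the space of continuous sections $\rho\mapsto a_\rho\in\mathscr S(\cN_\rho)$ with compact support in $K_{I_0}$. Continuity and seminorms refer to continuous local orthonormal frames of $E^+$. We identify $a_\rho$ with its Weyl quantization on $L^2(E_\rho^+)$, with Planck constant $1$, and $ab$ denotes the composition. Norms of families of operators include the supremum over $\rho$. For example, $\|aM_t\|=\sup_\rho\|a_{\varphi_t\rho}M_t|_{L^2(E^+_\rho)}\|$.

A \emph{lift} of $a\in\cA$ is a family $a_h\in S_{1/2}$, supported in a fixed compact subset of $p^{-1}((-\delta,\delta))$, with the following two properties.
\begin{itemize}
\item[(L1)] $|\partial^\alpha a_h|\le C_{\alpha N}h^{-|\alpha|/2}\ell^{-N}$ for all $\alpha$ and $N$.
\item[(L2)] If $h_j\to0$ and $K\ni\rho_j\to\rho\in K$, then $a_{h_j}(\rho_j+h_j^{1/2}\zeta)\to a_\rho(\pi_\rho\zeta)$ for all $\zeta$.
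\end{itemize}
By (L1), the convergence in (L2) holds in $C^\infty_{\rm loc}$ and does not depend on the coordinates. Applying the sequence alternative to points where the supremum is nearly attained, we get
\begin{equation}\label{eq:semi}
\limsup_{h\to0}\,\sup\big(h^{|\alpha|/2}\ell^N|\partial^\alpha a_h|\big)\le C_{\alpha N}\sup_{\rho,\,\zeta,\,|\alpha'|=|\alpha|}\la\zeta\ra^N|\partial_\zeta^{\alpha'}a_\rho(\zeta)|,
\end{equation}
with constants independent of $a$. In particular two lifts of $a$ differ by $o(1)$ in each seminorm of (L1).

To construct a lift, let $d\varsigma$ be the Riemannian measure on $K$, fix a small $\epsilon_1>0$, and put
\begin{equation}\label{eq:lift}
a_h(\rho')=(\pi h)^{d-n}\int_K\theta\Big(\frac{\dist(\rho,\rho')}{\epsilon_1}\Big)e^{-|\zeta-\pi_\rho\zeta|^2}a_\rho(\pi_\rho\zeta)\,d\varsigma(\rho),\qquad\zeta=h^{-1/2}\exp_\rho^{-1}\rho' .
\end{equation}
The integrand is smooth in $\rho'$, with derivatives $\cO(h^{-|\alpha|/2}\delta_h(\rho,\rho')^{-\infty})$. Since $\dim K=2(n-d)$, this gives (L1). For (L2), take $\rho'=\rho_j+h_j^{1/2}\zeta_0$ and write the variable of integration as $\rho_j+h_j^{1/2}(v+o(1))$, with $v\in T_{\rho_j}K$. By dominated convergence the limit is
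\[
\pi^{d-n}\int_{T_\rho K}e^{-|\zeta_0-\pi_\rho\zeta_0-v|^2}dv\ a_\rho(\pi_\rho\zeta_0)=a_\rho(\pi_\rho\zeta_0).
\]
Integrating \eqref{eq:lift} first in $\rho'$, and using the symplectic measures on $T^*X$, $K$ and $\cN_\rho$, we find
\begin{equation}\label{eq:intlift}
\int_{T^*X}a_h=h^d\Big(\int_K\int_{\cN_\rho}a_\rho(\zeta)\,d\zeta\,d\vol(\rho)+o(1)\Big).
\end{equation}
This formula then holds for every lift, because for large $N$ the integral of $\ell^{-N}$ over a compact subset of $p^{-1}((-\delta,\delta))$ is $\cO(h^d)$.

We define $\Op_K(a)=\Op(a_h)$, with $a_h$ given by \eqref{eq:lift}. This map is linear and respects adjoints. Its values are concentrated, by (L1) and Lemma \ref{l:schur}(a). Any other lift gives the same operator up to $o(1)$.

\begin{prop}\label{p:calc}
Let $a,b\in\cA$ and $t\in\RR$, and let $Y\in\Psi^0$ have an $h$-independent principal symbol.

\noindent{\rm(i)} Modulo $o(1)$ in operator norm,
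\begin{gather*}
\Op_K(a)\Op_K(b)\equiv\Op_K(ab),\qquad Y\Op_K(a)\equiv\Op_K(a)Y\equiv\Op_K(\sigma(Y)|_K\,a),\\
U(-t)\Op_K(a)U(t)\equiv\Op_K(M_{-t}aM_t).
\end{gather*}

\noindent{\rm(ii)} $\limsup\|\Op_K(a)\|\le\|a\|$.

\noindent{\rm(iii)} $\|\Op_K(a)\|_{\tr}=\cO(h^{d-n})$, and
\[
\tr\big(\Op_K(a)\Op_K(b)\big)=(2\pi h)^{d-n}\Big(\int_K\tr(a_\rho b_\rho)\,d\vol(\rho)+o(1)\Big).
\]
\end{prop}

\begin{proof}
(i) The function $\sigma(Y)a_h$ is a lift of $\sigma(Y)|_Ka$. Since $d\varphi_t$ commutes with the projections $\pi$, the function $a_h\circ\varphi^0_t$ is a lift of $\rho\mapsto a_{\varphi_t\rho}\circ d\varphi_t$, which is the Weyl symbol of $M_{-t}aM_t$. So the last two statements follow from \eqref{eq:half}.

For the product, \eqref{eq:half} gives $\Op(a_h)\Op(b_h)\equiv\sum_\gamma(\phi_\gamma a_h)^w(\phi_\gamma b_h)^w$, so we may work in one chart. Let $c_h$ be the Weyl symbol of $a_h^wb_h^w$ there. At every point $\rho'$,
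\[
c_h(\rho'+h^{1/2}\,\cdot\,)=a_h(\rho'+h^{1/2}\,\cdot\,)\,\#\,b_h(\rho'+h^{1/2}\,\cdot\,),
\]
where $\#$ is the Weyl product with Planck constant $1$. On bounded subsets of $S(1)$ this product is continuous for the $C^\infty_{\rm loc}$ topology \cite[Theorem 18.5.4]{Ho}.

Consider any sequence $(\rho'_j,h_j)$ with $h_j\to0$. After passing to a subsequence, either the rescalings of $a_h$, $b_h$ and $(ab)_h$ at $\rho_j'$ all tend to $0$, or \eqref{eq:seq} holds. In the second case $c_{h_j}(\rho_j+h_j^{1/2}\,\cdot\,)$ tends to
\[
(a_\rho\circ\pi_\rho)\,\#\,(b_\rho\circ\pi_\rho)=(ab)_\rho\circ\pi_\rho .
\]
The equality follows from the symplectic invariance of $\#$, since $T_\rho K$ and $\cN_\rho$ are symplectically orthogonal. In both cases $h^{|\alpha|/2}\partial^\alpha(c_h-(ab)_h)$ tends to $0$ along the sequence. It therefore tends to $0$ uniformly, and the $L^2$ bound for symbols in $S(1)$ gives the claim.

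(ii) Put $b=a^*a$. The map $F\mapsto b_\rho Fb_\rho$ is continuous from bounded operators to operators with Schwartz symbols, uniformly in $\rho$. By (i), \eqref{eq:CV} and \eqref{eq:semi},
\[
\limsup\|\Op_K(a)\|^{2j}=\limsup\|\Op_K(b^j)\|\le C_b\|b\|^{j-2},
\]
with $C_b$ independent of $j\geq2$. Take the $2j$-th root and let $j\to\infty$.

(iii) The trace norm bound follows from \eqref{eq:CV} and (L1). By \eqref{eq:half}, the trace of the product equals
\[
\sum_\gamma\tr\big((\phi_\gamma'a_h)^w(\phi_\gamma^2b_h)^w\big)+\cO(h^{d-n+1/2})=(2\pi h)^{-n}\int a_hb_h+\cO(h^{d-n+1/2}).
\]
The function $a_hb_h$ is a lift of the pointwise product of the symbols. The integral of that product over $\cN_\rho$ is $(2\pi)^d\tr(a_\rho b_\rho)$. Now apply \eqref{eq:intlift}.
\end{proof}

\subsection{The linearized propagator}

Fix $\nu_*>0$ and $s>\nu_*/\lambda$ with $s-d/2\notin\mathbb Z$. On each fibre of $E^+$ we use the norm
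\[
\|f\|_\cH=\|\la D_y\ra^s\la y\ra^{-2s}f\|_{L^2}.
\]
Let $k_0$ be the least nonnegative integer greater than $s-d/2$. For $f\in\cH$, let $\mathsf Tf$ be the Taylor polynomial of $f$ at $0$ of degree less than $k_0$. Its coefficients are bounded by $C\|f\|_\cH$, by the Sobolev embedding.

\begin{lem}\label{l:hardy}
For $t\ge0$ we have $\|\la y\ra^{-2s}M_t(f-\mathsf Tf)\|\le Ce^{-s\lambda t}\|f\|_\cH$.
\end{lem}

\begin{proof}
The left hand side equals $\|\la J_ty\ra^{-2s}(f-\mathsf Tf)\|$, and $\la J_ty\ra^{-2s}\le Ce^{-s\lambda t}|y|^{-s}\la y\ra^{-s}$. On $\{|y|\ge1\}$ we bound the contributions of $f$ and $\mathsf Tf$ separately. On $\{|y|\le1\}$ we use Hardy's inequality,
\[
\big\||y|^{-s}(f-\mathsf Tf)\big\|_{L^2(|y|\le1)}\le C\|\theta(|y|)f\|_{H^s},
\]
whose proof we recall. Let $\sum_{j\ge0}f_j$ be a Littlewood--Paley decomposition of $\theta(|y|)f$, so that $\|\partial^\alpha f_j\|_{L^\infty}\le C2^{j(|\alpha|+d/2)}\|f_j\|$. On the shell $|y|\sim2^{-l}$, the $L^2$ norm of $f_j-\mathsf Tf_j$ is at most
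\[
C2^{(j-l)(k_0+d/2)}\|f_j\|\ \ \text{if }j\le l,\qquad C\Big(1+\sum_{k<k_0}2^{(j-l)(k+d/2)}\Big)\|f_j\|\ \ \text{if }j>l .
\]
After multiplication by $2^{ls}$, both are at most $C2^{-c|j-l|}2^{js}\|f_j\|$ for some $c>0$. Young's inequality for sequences completes the proof.
\end{proof}

Let $\nu<\nu_*$ be a gap value. For a function $f$ which is smooth near $0\in E^+_\rho$, let $qf\in\cF^\nu_\rho$ be obtained by projecting each term of its Taylor series onto $\cF_k$ along $\cG_k$. The finite rank projector $q$ commutes with $M_t$.

\begin{prop}\label{p:split}
Let $a\in\cA$ and $\epsilon>0$. For $t_2>0$ define elements of $\cA$ by
\[
a_2=aM_{-t_2}\,q\,\theta(|D_y|)\,M_{t_2},\qquad a_1=a-a_2 .
\]
If $t_2$ is large enough, and $t_1$ is large enough depending on $t_2$, then
\begin{equation}\label{eq:split}
\|a_1M_{t_1}\|_{\cH\to L^2}\le\epsilon e^{-\nu t_1},\qquad\|a_2M_{-t_2}\|_{\cH\to L^2}\le\epsilon e^{\nu t_2}.
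\end{equation}
Moreover $\|a_2b-aqb\|\to0$ as $t_2\to\infty$, for each $b\in\cA$. If $\nu\le0$, then $a_2=0$.
\end{prop}

\begin{proof}
The coefficients of $q\theta(|D_y|)f$ are pairings of $f$ with Schwartz functions, and $a$ maps polynomials to Schwartz functions. Hence $a_2\in\cA$, and \eqref{eq:gap} gives
\[
\|a_2M_{-t_2}\|_{\cH\to L^2}\le C_a\|M_{-t_2}|_{\cF^\nu}\|\le C_ae^{(\nu-\beta)t_2}.
\]
Fix $t_2$ so that the second inequality in \eqref{eq:split} holds. The multiplier $\theta(|D_y|)$ is the identity on polynomials, so $a_1$ vanishes on $\cF^\nu$. Therefore
\[
a_1M_tf=a_1M_t(f-\mathsf Tf)+a_1M_t(1-q)\mathsf Tf .
\]
Here $a_1\la y\ra^{2s}$ is bounded on $L^2$, and $(1-q)\mathsf Tf\in\bigoplus_{k<k_0}\cG_k$. By Lemma \ref{l:hardy} and \eqref{eq:gap},
\[
\|a_1M_t\|_{\cH\to L^2}\le C_{a_1}\big(e^{-s\lambda t}+e^{-(\nu+\beta)t}\big).
\]
This gives the first inequality, since $s\lambda>\nu$.

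Finally, $a_2=aq\,\theta(|{}^TJ_{t_2}^{-1}D_y|)$, and this multiplier tends to the identity on $\mathscr S$ as $t_2\to\infty$, uniformly on bounded sets. If $\nu\le0$, then $q=0$.
\end{proof}

\section{Microlocal weights and estimates away from the trapped set}\label{s:weights}

\subsection{Cut-offs and the weight}

Fix $\tau>0$ so large that
\begin{equation}\label{eq:tau}
2^{s+1}e^{-s\lambda\tau}\le\tfrac14e^{-\nu_*\tau},
\end{equation}
and that $Ce^{-\lambda\tau}\le\frac12$ for the constant in Lemma \ref{l:g}(iii). By a \emph{cut-off} we mean an operator $A=\psi_0(P_0)\Op(\vartheta)\in\Psi^\comp$, where
\begin{gather*}
\psi_0\in\CIc(I_0;[0,1]),\quad\psi_0=1\text{ near }I,\\
\vartheta\in\CIc(\{r<2\varepsilon\};[0,1]),\quad\vartheta=1\text{ on }\{r\le\varepsilon\}.
\end{gather*}
We require $\varepsilon$ to be so small that $\varphi_t(\WF(A))\subset\cV$ for $|t|\le\tau$, and that Lemma \ref{l:g}(iii) applies on $\{r<2\varepsilon\}$. Then $\|A\|\le\frac32$ for small $h$, and $\WF([P_0,A])\cap\overline K=\varnothing$. The operators
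\[
A_+=U(-\tau)AU(\tau)(1-A),\qquad A_-=(1-A)U(\tau)AU(-\tau)
\]
belong to $\Psi^\comp$ and satisfy
\begin{equation}\label{eq:Apm}
\WF(A_\pm)\cap\Gamma_I^\pm=\varnothing .
\end{equation}
Indeed, suppose that $\rho\in\Gamma^\pm_I$ and $\varphi_{\pm\tau}\rho\in\WF(A)$. The trajectory between these points lies in $\cV$, so $\varphi_{\pm\tau}\rho\in\Gamma_I^\pm$. Hence $r(\rho)\le\frac12r(\varphi_{\pm\tau}\rho)<\varepsilon$, and $\rho\notin\WF(1-A)$.

Fix a cut-off $A$, and let $Y'$ be given by (P2) for $Y=A_+$. There are cut-offs with wave front set in any neighbourhood of $K_I$. We fix a second one, $A_0$, such that
\begin{equation}\label{eq:A0}
\WF(A_0)\cap\big(\WF(1-A)\cup\WF(Y')\big)=\varnothing .
\end{equation}

For $L\ge1$ define
\[
m=\Big(\frac{Lh^{1/2}+g_+}{Lh^{1/2}+g_-}\Big)^s .
\]
The functions $g_\pm$ are Lipschitz, so $m(\rho)/m(\rho')\le(1+CL^{-1}\delta_h(\rho,\rho'))^{2s}$. Thus $m$ is a weight with $N_0=2s+1$ and $\kappa\le C/L$. Since $g_\pm\le Cr$,
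\begin{equation}\label{eq:range}
\ell^{-s}/C\le m\le C\ell^s,\qquad h^{s/2}\|u\|/C\le\|u\|_m\le Ch^{-s/2}\|u\|.
\end{equation}

\subsection{Estimates in the weighted norm}

\begin{lem}\label{l:LY}
Let $L$ be large, let $Y\in\{A,A_0\}$, and let $F_t$ be $YU(t)$ or $U(t)Y$. Then $F_t$ is $\cO(1)_{m\to m}$ and $\cO(1)_{m/\ell\to m/\ell}$ for $0\le t\le\tau$, and
\begin{equation}\label{eq:LY}
\|F_\tau u\|_m\le\tfrac14e^{-\nu_*\tau}\|u\|_m+C\|u\|_{m/\ell}.
\end{equation}
\end{lem}

\begin{proof}
In both cases $F_t=U(t)Y_t$, where $Y_t\in\Psi^\comp$, $\|Y_t\|\le\frac32$ and $\varphi_{[0,t]}(\WF(Y_t))\subset\cV$. Write $e=Lh^{1/2}$. Near $\WF(Y_t)$,
\[
\frac{m\circ\varphi_t}m=\Big(\frac{e+g_+\circ\varphi_t}{e+g_+}\Big)^s\Big(\frac{e+g_-}{e+g_-\circ\varphi_t}\Big)^s,
\]
and both factors are at most $1$ by Lemma \ref{l:g}(ii). Also $\ell\circ\varphi_t\asymp\ell$. The boundedness statements now follow from Lemma \ref{l:schur}(b).

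Let $t=\tau$. The first factor is at most $2^s\exp(-s\lambda\tau)$ where $g_+\ge e\exp(\lambda\tau)$, and so is the second where $g_-\ge e$. By Lemma \ref{l:g}(i), one of these conditions holds unless $\ell\le C_L$. Hence
\[
m\circ\varphi_\tau\le2^s\exp(-s\lambda\tau)\,m+C_L\,m/\ell\quad\text{near }\WF(Y_\tau).
\]
Choose $L$ so that $\frac32+C\kappa\le2$ in Lemma \ref{l:schur}(b). Then \eqref{eq:LY} follows from \eqref{eq:tau}.
\end{proof}

The constant $L$ is now fixed. The next lemma relates $\|\cdot\|_m$ to the model norm $\cH$.

\begin{lem}\label{l:transfer}
There is $C_1$ such that, for all $a\in\cA$ and $t\in\RR$,
\[
\limsup\|\Op_K(a)U(t)\|_{m\to1}\le C_1\|aM_t\|_{\cH\to L^2}.
\]
\end{lem}

\begin{proof}
The operators $U(t)$ and $M_t$ are unitary. By Proposition \ref{p:calc}(i) and \eqref{eq:upgrade}, it is therefore enough to treat $t=0$.

Let $c=\la D_y\ra^s\la y\ra^{-2s}$. All derivatives of its Weyl symbol $c(y,\eta)$ are $\cO(\la\eta\ra^s\la y\ra^{-2s})$ \cite[Theorem 4.18]{Zw}. Let $c_R\in\cA$ have the symbol $\psi_1(p(\rho))\theta(|\zeta|/R)c(\zeta)$, where $R\ge1$ and $\psi_1\in\CIc(I_0;[0,1])$ equals $1$ on $p(\supp a)$. Along a sequence \eqref{eq:seq} with $\rho\in K_{I_0}$, Lemma \ref{l:limit} gives
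\[
\liminf m(\rho_j')\ge\frac1C\Big(\frac{\max(1,|\eta|/C-C|y|)}{\la y\ra}\Big)^s\ge\frac1{C'}\la\eta\ra^s\la y\ra^{-2s}.
\]
The ratio $h^{|\alpha|/2}|\partial^\alpha(c_R)_h|/m$ thus has upper limit at most $C_\alpha$ along such a sequence. In the other cases of the sequence alternative it tends to $0$, by (L1), (L2) and \eqref{eq:range}. Lemma \ref{l:schur}(a) now gives $\limsup\|\Op_K(c_R)\|_{m\to1}\le C_1$, with $C_1$ independent of $R$ and $\psi_1$.

Put $a'=ac^{-1}\in\cA$, so that $\|a'\|=\|a\|_{\cH\to L^2}$. By Proposition \ref{p:calc} and \eqref{eq:upgrade},
\[
\limsup\|\Op_K(a'c_R)\|_{m\to1}\le C_1\|a'\| .
\]
As $R\to\infty$, $a-a'c_R$ tends to $0$ in $\mathscr S$, uniformly in $\rho$. By \eqref{eq:semi} and Lemma \ref{l:schur}(a), its contribution to the upper limit tends to $0$.
\end{proof}

We also need a cut-off to the $Rh^{1/2}$ neighbourhood of $K$. Choose $\psi\in\CIc(I_0;[0,1])$ equal to $1$ near $p(\WF(A))$. For $R\ge1$ put
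\[
b_R=\psi(p(\rho))\,\theta(|\zeta|/R)\in\cA,\qquad B_R=\Op_K(b_R).
\]

\begin{lem}\label{l:B}
There are operators $B_R'$ such that $(1-B_R)Y=B_R'Y$ and $Y(1-B_R)=YB_R'$ modulo $\cO(h^\infty)$, for $Y\in\{A,A_0\}$. For $h<h_0(R)$, and with $C$ independent of $R$,
\[
\|B_R\|_{m\to m}+\|B_R\|_{m/\ell\to m/\ell}+\|B_R'\|_{m\to m}\le C,\qquad\|B_R'\|_{m\to m/\ell}\le C/R .
\]
\end{lem}

\begin{proof}
Put $B_R'=\Op(\psi(p)\vartheta'-(b_R)_h)$, where $\vartheta'\in\CIc(T^*X)$ equals $1$ near $\overline K\cup\WF(A)$. The identities hold because $\Op(\psi(p)\vartheta')=1$ microlocally near $\WF(A)$.

Along a sequence \eqref{eq:seq}, the rescaled symbol of $B_R'$ tends to $\psi(p(\rho))(1-\theta(|\pi_\rho\zeta|/R))$. The derivatives of this function are bounded uniformly in $R$, and vanish unless $\lim\ell(\rho_j')\ge R/C$. Along sequences with $\ell\to\infty$, the rescaled derivatives of $(b_R)_h$ tend to $0$. The bounds follow from the sequence alternative and Lemma \ref{l:schur}(a).
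\end{proof}

\section{Resolvent estimates: Proof of Theorem \ref{t:2}{\rm(i)}}\label{s:res}

For a function of $t\in\RR$ we write $[u]_m=\sup_te^{\nu t}\|u(t)\|_m$, and $[u]=[u]_1$.

\begin{prop}\label{p:main}
Let $\nu_0<\nu_*$ be a gap value. The following holds uniformly for $\nu$ near $\nu_0$ and small $h$. If $u\in C^1(\RR;H^{m_P})$, $[u]<\infty$ and $f=(hD_t+\tP)u$, then $[Au]_m\le C\cE$, where
\[
\cE=h^{-1}\sup_t\int_t^{t+1}e^{\nu t'}\|f(t')\|_m\,dt'+h^{-s/2}[A_+u]+\cO(h^\infty)[u].
\]
\end{prop}

\begin{proof}
Put $v=Au$, and note that $[v]_m$ is finite. For $0\le t'\le\tau$ we have $AU(t')(\tP-P_0)=\cO(h^\infty)$. Also $AU(\tau)=AU(\tau)A+U(\tau)A_+$. Duhamel's formula therefore gives
\begin{align*}
v(t)={}&AU(\tau)v(t-\tau)+U(\tau)A_+u(t-\tau)\\
&+\frac ih\int_0^\tau AU(t')f(t-t')\,dt'+\cO(h^\infty)e^{-\nu t}[u].
\end{align*}
For $\nu_0-1\le\nu\le\nu_*$, Lemma \ref{l:LY} and \eqref{eq:range} yield
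\[
[v]_m\le\tfrac14[v]_m+C[v]_{m/\ell}+C\cE .
\]
Next, $v=B_R^2v+(1+B_R)B_R'v+\cO(h^\infty)u$, and $B_R$ is concentrated. By Lemma \ref{l:B},
\[
[v]_{m/\ell}\le C_R[B_Rv]+CR^{-1}[v]_m+\cO(h^\infty)[u].
\]
Fixing $R$ large, we obtain
\begin{equation}\label{eq:reduce}
[v]_m\le C_2[B_Rv]+C\cE .
\end{equation}

We have $(hD_t+P_0)v=Af+[P_0,A]u+\cO(h^\infty)u$, and $\WF([P_0,A])$ does not meet $\overline K$. So for $a\in\cA$ and any fixed $T\in\RR$,
\begin{equation}\label{eq:duh}
\begin{split}
\Op_K(a)v(t)={}&\Op_K(a)U(T)v(t-T)\\
&+\frac ih\int_0^T\Op_K(a)U(t')Af(t-t')\,dt'+\cO(h^\infty)e^{-\nu t}[u].
\end{split}
\end{equation}
The operator $\Op_K(a)U(t')A$ is concentrated, so the integral term has norm at most $C_{a,T}e^{-\nu t}\cE$.

Split $b_R=a_1+a_2$ by Proposition \ref{p:split} for the gap value $\nu_0$, with $\epsilon=1/(16C_1C_2)$. Apply \eqref{eq:duh} to $a_1$ with $T=t_1$, and to $a_2$ with $T=-t_2$. For small $h$, Lemma \ref{l:transfer} gives
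\[
[B_Rv]\le2C_1\epsilon\big(e^{(\nu-\nu_0)t_1}+e^{(\nu_0-\nu)t_2}\big)[v]_m+C\cE .
\]
For $\nu$ near $\nu_0$ both exponentials are at most $2$. The coefficient of $[v]_m$ is then at most $1/(2C_2)$, and \eqref{eq:reduce} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}{\rm(i)}]
Let $\nu_0\in\Theta$. We can choose the parameters so that $\nu_*>\max(\nu_0,0)$ and $s<\max(\nu_0,0)/\lambda_{\min}+\epsilon/2$. Let $(\tP-z)u_0=f_0$, with $z\in I-i\nu h$ and $\nu$ near $\nu_0$. Apply Proposition \ref{p:main} to $u(t)=e^{-itz/h}u_0$. By (P2) and \eqref{eq:range},
\[
\|Au_0\|\le Ch^{-s/2}\|Au_0\|_m\le Ch^{-1-s}\|f_0\|+\cO(h^\infty)\|u_0\|.
\]
Then (P1) gives $\|u_0\|\le Ch^{-1-s}\|f_0\|$. The operator $\tP-z$ has index zero, so it is invertible, with the required bound for $\nu$ near $\nu_0$. Finitely many such neighbourhoods cover $\Theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:3}]
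As in \cite[\S7]{NZ}, we use the maximum principle. Let $E\in I$ and $\nu_1=\lambda_0/2-\epsilon$, and let $I'$ be a slightly larger interval. Consider
\[
e^{-(z-E)^2/h^2}h^{ic_0z/h}\cR(z),\qquad z\in I'+ih[-\nu_1,1/\log(1/h)].
\]
By Theorem \ref{t:2}(i), this function is holomorphic in the rectangle. It is $\cO(h^\infty)$ on the vertical sides and $\cO(h^{-1})$ on the bottom side. On the top side it is $\cO(h^{-1}\log(1/h))$, since $\|\cR(z)\|\le1/\Im z$. The last bound therefore holds throughout, and we evaluate it at $\Re z=E$.
\end{proof}

\section{The Weyl law: Proof of Theorem \ref{t:2}{\rm(ii)}}\label{s:weyl}

Let $\nu>0$ be a gap value, and take $\nu_*>\nu$. Note that $-1$ is also a gap value. Let $z_j$ be the eigenvalues of $\tP$ in the strip $\Sigma=\{-\nu h<\Im z<h\}$, repeated according to multiplicity. In this section $I\subset(-\delta,\delta)$ is an arbitrary compact interval, and $\chi\in\CIc(\RR)$ is supported in its interior. Let $\tilde\chi\in\CIc(\CC)$ be an almost analytic extension of $\chi$, supported in $\{\Re z\in\supp\chi\}$. For $\mu\in\{-1,\nu\}$ define
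\begin{gather*}
G_\mu(t)=\frac1{2\pi i}\int_{\RR-i\mu h}e^{-itz/h}\tilde\chi(z)\cR(z)\,dz,\\
\Pi_\chi(t)=G_{-1}(t)-G_\nu(t),\qquad\hPi_\chi(t)=A_0\Pi_\chi(t)A_0 .
\end{gather*}
We omit $t$ when $t=0$. We have
\begin{equation}\label{eq:green}
(hD_t+\tP)G_\mu=hD_tG_\mu+G_\mu\tP=k_\mu(t),\qquad k_\mu(t)=\frac1{2\pi i}\int_{\RR-i\mu h}e^{-itz/h}\tilde\chi(z)\,dz .
\end{equation}
Integration by parts gives $k_\mu(t)=\cO(e^{-\mu t}\la t/h\ra^{-\infty})$. For bounded $t$, Stokes' formula gives $k_\mu(t)=(2\pi i)^{-1}\hat\chi(t/h)+\cO(h^\infty)$.

By Theorem \ref{t:2}(i), $e^{\mu t}G_\mu(t)$ is polynomially bounded in $h$, uniformly in $t$. By (P2) and \eqref{eq:A0}, $A_+\cR(z)A_0=\cO(h^\infty)$ on the contours. Proposition \ref{p:main}, applied to $G_\mu(t)A_0u_0$, thus gives
\begin{equation}\label{eq:Gbound}
\|AG_\mu(t)A_0\|_{m\to m}\le Ce^{-\mu t},\qquad t\in\RR .
\end{equation}

\subsection{A trace formula}

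\begin{lem}\label{l:trace}
{\rm(i)} If $Y_\pm\in\Psi^0$ and $\WF(Y_\pm)\cap\Gamma_I^\pm=\varnothing$, then $Y_+\Pi_\chi(t)$ and $\Pi_\chi(t)Y_-$ are $\cO(h^\infty)$ for bounded $t$.

\noindent{\rm(ii)} If $\chi_1$ is supported in the interior of $I$ and equals $1$ near $\supp\chi$, then $\hPi_\chi\hPi_{\chi_1}=\hPi_\chi+\cO(h^\infty)$ in trace norm.

\noindent{\rm(iii)} The number of $z_j$ with $\Re z_j\in\supp\chi$ is polynomially bounded in $h$, and
\[
\sum_j\tilde\chi(z_j)=\tr\hPi_\chi+\cO(h^\infty).
\]
\end{lem}

\begin{proof}
(i) Choose a self-adjoint $Q$ as in (P3), with $\WF(Q)$ disjoint from the wave front sets of the operators which (P2) associates with $Y_+$ and $Y_-^*$. If $u=\cR_QQf$, then $(\tP-z)u=Q(f+iu)$. So (P2) and its adjoint version give
\begin{equation}\label{eq:YQ}
Y_+\cR_QQ=\cO(h^\infty),\qquad Q\cR_QY_-=\cO(h^\infty).
\end{equation}
These hold in trace norm too, because $Q$ is compactly microlocalized. The function $\cR_Q$ is holomorphic over $I$, so Stokes' formula gives
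\begin{equation}\label{eq:PiQ}
\Pi_\chi(t)=\frac1{2\pi i}\int_{\partial\Sigma}e^{-itz/h}\tilde\chi\,(\cR_Q-\cR)\,dz+\cO(h^\infty).
\end{equation}
Since $\cR_Q-\cR=i\cR_QQ\cR=i\cR Q\cR_Q$, this proves (i).

(ii) By \S\ref{s:res}, the resolvent is polynomially bounded over $I$ in $ch$-neighbourhoods of the two lines, for some $c>0$. Up to $\cO(h^\infty)$, we may therefore define $\Pi_{\chi_1}$ using a slightly wider strip $\Sigma'$. For $z\in\partial\Sigma$ and $z'\in\partial\Sigma'$,
\[
\int_{\partial\Sigma}\frac{\tilde\chi(z)}{z'-z}\,dz=\cO(h^\infty),\qquad\frac1{2\pi i}\int_{\partial\Sigma'}\frac{\tilde\chi_1(z')}{z'-z}\,dz'=\tilde\chi_1(z)+\cO(h^\infty).
\]
The identity $\cR(z)\cR(z')=(\cR(z')-\cR(z))/(z'-z)$ now gives $\Pi_\chi\Pi_{\chi_1}=\Pi_\chi+\cO(h^\infty)$.

The set $\WF(1-A_0^2)$ does not meet $\Gamma_I^+\cap\Gamma_I^-$. Hence we can write
\begin{equation}\label{eq:Ysplit}
1-A_0^2=Y_++Y_-,
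\end{equation}
with $Y_\pm$ as in (i). It follows that $\Pi_\chi A_0^2\Pi_{\chi_1}=\Pi_\chi+\cO(h^\infty)$. We multiply on both sides by $A_0$, whose trace norm is $\cO(h^{-n})$.

(iii) Take $Q$ adapted to the operators in \eqref{eq:Ysplit}, and put $\cD(z)=\det(1+iQ\cR_Q(z))$. Since $\tP-z=(1+iQ\cR_Q)(\tP-iQ-z)$, we have
\[
\cD'/\cD=\tr(\cR_Q-\cR),\qquad1/\cD=\det(1-iQ\cR).
\]
In particular the zeros of $\cD$ are the eigenvalues, with their algebraic multiplicities. For some $N$ we have $\log|\cD|\le h^{-N}$ on $I+ih[-C_0,C_0]$, and $\log|\cD|\ge-h^{-N}$ on $\partial\Sigma$ over $I$.

Apply Jensen's formula and the mean value inequality on discs of radius $\cO(h)$ centred on the line $\Im z=h$. They show that the number of zeros, and the $L^1$ norm of $\log|\cD|$, are polynomially bounded on $\Sigma\cap\{\Re z\in\supp\chi\}$. By the Cauchy--Green formula,
\[
\sum_j\tilde\chi(z_j)=\frac1{2\pi i}\int_{\partial\Sigma}\tilde\chi\,\frac{\cD'}{\cD}\,dz-\frac2\pi\int_\Sigma\bar\partial\tilde\chi\;\partial\log|\cD|\;d\Re z\,d\Im z .
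\]
One integration by parts shows that the last term is $\cO(h^\infty)$. The first term is the trace of the integral in \eqref{eq:PiQ} at $t=0$. By \eqref{eq:YQ}, \eqref{eq:Ysplit} and the cyclicity of the trace, it equals $\tr\hPi_\chi+\cO(h^\infty)$.
\end{proof}

\subsection{Localization of the trace}

\begin{lem}\label{l:loc}
$\displaystyle\lim_{R\to\infty}\limsup_{h\to0}h^{n-d}\big|\tr\big(\hPi_\chi(1-B_R^3)\big)\big|=0$.
\end{lem}

\begin{proof}
Take $\chi_1$ as in Lemma \ref{l:trace}(ii). By \eqref{eq:green}, the derivative of $\Pi_{\chi_1}(t-t')U(t')A_0$ with respect to $t'\in[0,\tau]$ is $\cO(h^\infty)$. By \eqref{eq:Apm} for the cut-off $A_0$ and Lemma \ref{l:trace}(i), $\Pi_{\chi_1}(t-\tau)(1-A_0)U(\tau)A_0=\cO(h^\infty)$. So, with $F=U(\tau)A_0$,
\[
\hPi_{\chi_1}(t)=\hPi_{\chi_1}(t-\tau)F+\cO(h^\infty)
\]
for bounded $t$. For fixed $j\geq1$ it follows that
\[
\hPi_{\chi_1}(1-B_R)=\hPi_{\chi_1}(-j\tau)F^jB_R'+\cO(h^\infty).
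\]
By \eqref{eq:Gbound}, $\|\hPi_{\chi_1}(-j\tau)\|_{m\to m}\le Ce^{\nu_*j\tau}$, with $C$ independent of $j$. Iterating Lemma \ref{l:LY} gives
\[
\|F^ju\|_m\le4^{-j}e^{-\nu_*j\tau}\|u\|_m+C_j\|u\|_{m/\ell}.
\]
By Lemma \ref{l:B} and the identity $1-B_R^3=(1-B_R)(1+B_R+B_R^2)$, we get
\[
\epsilon_R:=\limsup\|\hPi_{\chi_1}(1-B_R^3)\|_{m\to m}\le C4^{-j}+C_j'/R .
\]
Since $j$ is arbitrary, $\epsilon_R\to0$ as $R\to\infty$.

Let $\|\cdot\|_{\tr,m}$ be the trace norm for the Hilbert norm $\|\cdot\|_m$. Lemma \ref{l:trace}(ii) gives
\begin{equation}\label{eq:absorb}
\|\hPi_\chi(1-B_R^3)\|_{\tr,m}\le(\epsilon_R+o(1))\|\hPi_\chi\|_{\tr,m}+\cO(h^\infty).
\end{equation}
On the other hand,
\[
\|\hPi_\chi B_R^3\|_{\tr,m}\le\|\hPi_\chi\|_{m\to m}\|B_R\|_{1\to m}\|B_R\|_{\tr}\|B_R\|_{m\to1}\le C_Rh^{d-n}.
\]
Using one value of $R$ with $\epsilon_R<\frac12$, we obtain $\|\hPi_\chi\|_{\tr,m}\le Ch^{d-n}$. The lemma now follows from \eqref{eq:absorb}, since the trace does not depend on the choice of an equivalent norm.
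\end{proof}

\subsection{The symbol of the spectral projector}

\begin{lem}\label{l:symbol}
Let $q$ be the projector onto $\cF^\nu$. For fixed $R$,
\[
B_R\hPi_\chi B_R=\Op_K\big(\chi(p)\,b_R\,q\,b_R\big)+o(1)\quad\text{in operator norm.}
\]
\end{lem}

\begin{proof}
Put $a=\sigma(A_0)|_K\,b_R$ and $v_\mu(t)=AG_\mu(t)A_0B_R$. By \eqref{eq:Gbound}, $\|v_\mu(t)\|_{1\to m}\le C_Re^{-\mu t}$. Recall that $A_0A$ and $AA_0$ equal $A_0$ modulo $\cO(h^\infty)$. By Proposition \ref{p:calc}(i) and \eqref{eq:upgrade},
\begin{equation}\label{eq:BPB}
B_R\hPi_\chi B_R=\Op_K(a)\big(v_{-1}(0)-v_\nu(0)\big)+o(1).
\end{equation}
Given $\epsilon>0$, split $a=a_1^\mu+a_2^\mu$ by Proposition \ref{p:split} for each of the two gap values $\mu$. We apply \eqref{eq:duh} at $t=0$, with $f(t)=k_\mu(t)A_0B_R$. Put $\chi_-(x)=(2\pi)^{-1}\int_{-\infty}^0e^{itx}\hat\chi(t)\,dt$. For fixed $T\neq0$, and modulo $\cO(h^\infty)$,
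\[
\frac ih\int_0^TU(t')k_\mu(-t')\,dt'=\begin{cases}\chi_-(P_0),&T>0,\\ \chi_-(P_0)-\chi(P_0),&T<0.\end{cases}
\]
Take $T=t_1$ for $a_1^\mu$ and $T=-t_2$ for $a^\mu_2$. By \eqref{eq:split} and Lemma \ref{l:transfer}, the first term on the right of \eqref{eq:duh} is then $\cO_R(\epsilon)$ for small $h$. Adding the two identities gives
\[
\Op_K(a)v_\mu(0)=\big(\Op_K(a)\chi_-(P_0)-\Op_K(a_2^\mu)\chi(P_0)\big)A_0B_R+\cO_R(\epsilon).
\]
The terms containing $\chi_-$ cancel in \eqref{eq:BPB}, and $a_2^\mu=0$ for $\mu=-1$. Since $\sigma(A_0)=1$ on $K_I$, Proposition \ref{p:calc}(i) gives
\[
B_R\hPi_\chi B_R=\Op_K\big(\chi(p)\,a_2^\nu\,b_R\big)+\cO_R(\epsilon)+o(1).
\]
By Proposition \ref{p:split}, we may take $t_2$ so large that $\|\chi(p)(a_2^\nu b_R-b_Rqb_R)\|\le\epsilon$. Proposition \ref{p:calc}(ii) completes the proof, since $\epsilon$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}{\rm(ii)}]
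Lemma \ref{l:symbol} and Proposition \ref{p:calc}(iii) give
\[
\tr(\hPi_\chi B_R^3)=\tr\big(B_R\cdot B_R\hPi_\chi B_R\big)=(2\pi h)^{d-n}\Big(\int_K\chi(p)\tr(b_R^2\,q\,b_R)\,d\vol+o(1)\Big).
\]
The trace under the integral is that of the endomorphism $qb_R^3$ of the finite dimensional space $\cF_\rho^\nu$. Over $K_I$, the symbol $b_R$ tends to $1$ in $S(\la\zeta\ra)$ as $R\to\infty$. Operators with symbols in this class map $\la y\ra^NH^k$ to $\la y\ra^{N+1}H^{k-1}$. A polynomial $f$ belongs to $\la y\ra^NH^k$ for some $N$ and all $k$. Hence $b_R^3f\to f$ in $C^\infty_{\rm loc}$, and the trace tends to $\rank\cF^\nu$ uniformly on $K_I$. Together with Lemmas \ref{l:trace}(iii) and \ref{l:loc}, this proves
\begin{equation}\label{eq:smooth}
\sum_j\tilde\chi(z_j)=(2\pi h)^{d-n}\Big(\int_K\chi(p)\rank\cF^\nu\,d\vol+o(1)\Big)
\end{equation}
for every $\chi\in\CIc((-\delta,\delta))$.

Let $N(J)$ be the number of $z_j$ with $\Re z_j\in J$. We have $\tilde\chi(z_j)=\chi(\Re z_j)+\cO(h)$. If $J'\Subset(-\delta,\delta)$ is an interval whose interior contains the compact interval $J$, then \eqref{eq:smooth} gives
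\[
N(J)\le Ch^{d-n}+ChN(J').
\]
We iterate this finitely many times and use the polynomial bound of Lemma \ref{l:trace}(iii). The result is $N(J)=\cO(h^{d-n})$. Thus \eqref{eq:smooth} holds with $\chi(\Re z_j)$ in place of $\tilde\chi(z_j)$. It remains to approximate the indicator function of the interval in the theorem from above and from below, using $\vol(K_{\partial I})=0$.
\end{proof}

\section{Scattering resonances: Proof of Theorem \ref{t:1}}

We use complex scaling, as presented in \cite[\S4.5]{DZ}. Let $B\subset\RR^n$ be an open ball containing the supports of $V$ and $\chi$. Let $\Phi$ be a smooth convex function which vanishes on $B$, satisfies $\|\Phi''\|\le\frac12$, and has $\nabla\Phi(x)=cx$ for large $|x|$, with $c>0$. Let $\tP$ be the restriction of $P$ to the contour $\{x+i\nabla\Phi(x)\}$. For $z$ near $[E_0-\delta,E_0+\delta]$, the operator $\tP-z:H^2\to L^2$ is Fredholm of index zero. Its eigenvalues there are the resonances, with the same multiplicities, and none of them has $\Im z>0$. Moreover $\chi(\tP-z)^{-1}\chi$ is the continuation of $\chi(P-z)^{-1}\chi$.

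Put $\eta=(1+(\Phi'')^2)^{-1}\xi$. The principal symbol of $\tP$ is $p_1-iw$, where
\[
p_1=|\eta|^2-|\Phi''\eta|^2+V=p+\cO(|\Phi''\eta|^2),\qquad w=2\la\Phi''\eta,\eta\ra\ge0 .
\]
Since $\Phi''\ge0$, we have $w=0$ exactly where $\Phi''\eta=0$. At those points $p_1=p$ and $dp_1=dp$. So a trajectory of $H_{p_1}$ which stays in $w^{-1}(0)$ is a trajectory of $H_p$. At the energies considered, $\tP-z$ is elliptic outside a compact subset of $T^*\RR^n$, and all bounded trajectories of $H_p$ lie over the convex hull of $\supp V$. Hence the sets $\Gamma^\pm_I$ defined by $(p_1,w)$ are compact, the trapped set is $K$, and $\tP=P$ microlocally near $\overline K$. The estimates (P1)--(P3) hold for the same reasons as before; see \cite[\S6.2]{DZ} and \cite[\S4.3]{Dy1} for the elliptic and propagation estimates in this setting.

These are the only properties of $\tP$ used in the proof of Theorem \ref{t:2}. The constructions of \S\S\ref{s:quant} and \ref{s:norms} apply to $X=\RR^n$ with a single chart. So the conclusions of Theorem \ref{t:2} hold for $\tP-E_0$. Theorem \ref{t:1} follows from the description of $\cF^\nu$ in \S\ref{s:ass}. \qed

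\end{document}
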